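\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\Sy}{{\mathcal S}}
\newcommand{\Al}{{\mathcal A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\bj}{{\mathbf j}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\la}{{\mathsf a}}
\newcommand{\lb}{{\mathsf b}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title{The 2-Modular Characters and the 2-Blocks\\ of the Alternating Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We express all irreducible $2$-modular Brauer characters of the alternating groups in terms of the graded characters of the symmetric groups, evaluated at $1$ and at $\sqrt{-1}$. We also prove that $2$-blocks of alternating groups of the same weight are derived equivalent.
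\end{abstract}

\section{Introduction and statement of the results}

Let $k$ be an algebraic closure of ${\mathbb F}_2$, let $\OO$ be its ring of Witt vectors and let $K$ be the field of fractions of $\OO$. Characters and Brauer characters take their values in $\OO$. The irreducible $k$-representations $D^\mu$ of the symmetric group $\Sy_n$ are indexed by the strict partitions $\mu$ of $n$ \cite{James}. For $n\geq2$, call $\mu$ \emph{splitting} if $D^\mu$ becomes reducible over the alternating group $\Al_n$. D.~Benson \cite{Benson} found these partitions:

\begin{Proposition}\label{P:Benson}
A strict partition $(\mu_1>\dots>\mu_{2s}\geq0)$ is splitting exactly when each of the pairs $(\mu_{2l-1},\mu_{2l})$ has difference at most $2$ and sum not congruent to $2$ modulo $4$.
\end{Proposition}

For splitting $\mu$, the restriction of $D^\mu$ has two irreducible summands, with Brauer characters $\varphi^\mu_+$ and $\varphi^\mu_-$. Their sum is a Brauer character of $\Sy_n$. So the problem of passing from the modular character table of $\Sy_n$ to that of $\Al_n$ is the problem of finding the difference $\varphi^\mu_+-\varphi^\mu_-$. J.~Murray \cite{Murray} determined how this function behaves under $g\mapsto g^{-1}$: it is multiplied by $(-1)^{m(\mu)}$, where
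\[
m(\mu):=\mu_2+\mu_4+\mu_6+\cdots.
\]
In this paper we determine the function itself.

The analogous problem for ordinary characters was solved by Frobenius. Fix a primitive cube root of unity $\omega\in\OO$. For odd $h>0$, let $\rho_h\in\OO$ be the square root of $(-1)^{(h-1)/2}h$ which is congruent modulo $4$ to $1$ if $h\equiv\pm1\pmod 8$, and to $1+2\omega$ if $h\equiv\pm3\pmod8$. Write
\[
g(h_1,\dots,h_r):=(1,2,\dots,h_1)(h_1+1,\dots,h_1+h_2)\cdots
\]
for the product of consecutive cycles of lengths $h_1,\dots,h_r$. If $\lambda$ is a self-conjugate partition of $n$ with diagonal hook lengths $h_1>\dots>h_r$, put $g_\lambda:=g(h_1,\dots,h_r)$ and $\rho_\lambda:=\rho_{h_1}\cdots\rho_{h_r}$. The $g_\lambda$ represent the classes of $\Sy_n$ which split in $\Al_n$. The character $\chi^\lambda$ restricts to $\chi^\lambda_++\chi^\lambda_-$, and we can label the summands so that
\begin{equation}\label{E:Frob}
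(\chi^\lambda_+-\chi^\lambda_-)(g_\nu)=\delta_{\lambda\nu}\,\rho_\lambda ;
\end{equation}
see \cite[Section~2.5]{JK}. Let $d_{\lambda\mu}$ denote the decomposition numbers of $\Sy_n$. For $\lambda$ self-conjugate and $\mu$ splitting, there is an integer $d^-_{\lambda\mu}$ such that the multiplicities of $\varphi^\mu_\pm$ in $\chi^\lambda_+$ are $\frac12(d_{\lambda\mu}\pm d^-_{\lambda\mu})$. By Clifford theory, the $d_{\lambda\mu}$ and the $d^-_{\lambda\mu}$ give the whole decomposition matrix of $\Al_n$.

Our answer uses the grading of $k\Sy_n$ due to Brundan and Kleshchev \cite{BK1}. This makes $D^\mu$ a direct sum of graded weight spaces $e(\bj)D^\mu$, for $\bj\in\{0,1\}^n$. Let $w$ be a word in four letters $\la_0,\la_1,\lb_0,\lb_1$. Replacing each $\la_j$ by $j$ and each $\lb_j$ by $j,j$ gives a sequence $\bj(w)$, whose length we call the \emph{size} of $w$. Let $t(w)$ be the number of letters $\lb_0,\lb_1$ in $w$. For $w$ of size $n$, the quotient
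\[
\ch(w,\mu):=\frac{\dim_v e(\bj(w))D^\mu}{(v+v^{-1})^{t(w)}}
\]
is a Laurent polynomial in $v$. Extend it linearly in $w$. Finally define linear combinations of words $\Psi_1,\Psi_3,\Psi_5,\dots$ by
\[
\Psi_1:=\la_0,\qquad \Psi_{h+2}:=\Psi_h\lb_j-\lb_j\Psi_h,\quad\text{where } j\equiv\tfrac{h+1}2\pmod 2 .
\]
Throughout, $\ii=\sqrt{-1}$.

\begin{Theorem}\label{T:main}
Let $\mu$ be a splitting partition of $n$. The characters $\varphi^\mu_\pm$ can be labelled so that, for every self-conjugate partition $\lambda$ of $n$, with diagonal hook lengths $h_1>\dots>h_r$, we have
\[
(\varphi^\mu_+-\varphi^\mu_-)(g_\lambda)=C_{\mu\lambda}\,\rho_\lambda,\qquad\text{where}\quad
C_{\mu\lambda}:=\ii^{\frac{n-r}2-m(\mu)}\,\ch(\Psi_{h_1}\cdots\Psi_{h_r},\mu)\big|_{v=\ii}.
\]
The $C_{\mu\lambda}$ are integers, and they form the inverse of the matrix $(d^-_{\lambda\mu})$.
\end{Theorem}

For example, the only non-zero weight space of $D^{(5,3)}$ belongs to $(0,1,1,0,0,1,1,0)$ and has graded dimension $(v+v^{-1})^3$. The word $\la_0\lb_1\lb_0\lb_1\la_0$ has coefficient $1$ in $\Psi_7\Psi_1$ and coefficient $-1$ in $\Psi_5\Psi_3$. So one of the two $4$-dimensional modules of $\Al_8\cong{\rm GL}_4(2)$ has Brauer character $\frac12(1+\rho_7)$ at $g(7,1)$ and $\frac12(1-\rho_5\rho_3)$ at $g(5,3)$.

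Theorem~\ref{T:main} shows that, in characteristic $2$, the graded decomposition matrix of $\Sy_n$ determines the Brauer character table and the decomposition matrix of $\Al_n$, for all $n$. To our knowledge, no general rule of this kind was available before. Murray's theorem is the part of the statement which depends only on the parity of the degrees (see Section~\ref{S:proof}).

The graded decomposition numbers of $\Sy_n$ are not known in closed form; see \cite{EL} for the connection with $p$-Kazhdan--Lusztig polynomials. Some input of this depth is unavoidable, as the explicit answer for Rouquier blocks shows. Let $\Delta(\alpha)$ and $L(\alpha)$ be the Weyl and irreducible modules of a general linear group of large rank over $k$, and let $\alpha'$ be the conjugate of $\alpha$.

\begin{Theorem}\label{T:rock}
Let $\kappa=(\ell,\ell-1,\dots,1)$, with $\ell\geq2d-1\geq1$. For partitions $\alpha,\beta$ of $d$, let $\lambda(\alpha)$ be the self-conjugate partition with diagonal hook lengths $2\ell+3-4p+4\alpha_p$, for $1\leq p\leq\lceil\ell/2\rceil$, and let $\mu(\beta):=\kappa+2(\beta_1,\beta_1,\beta_2,\beta_2,\dots)$. These are all the self-conjugate and all the splitting partitions with $2$-core $\kappa$ and weight $2d$. Up to a sign depending only on $\beta$,
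\[
d^-_{\lambda(\alpha)\mu(\beta)}=[\Delta(\alpha'):L(\beta')].
\]
\end{Theorem}

Our last result compares different blocks. A $2$-block of $\Sy_n$ of positive weight covers a single block of $\Al_n$, to which we assign the same weight. Chuang and Rouquier \cite{CR} proved that blocks of symmetric groups of equal weight are derived equivalent. For odd primes, Marcus \cite{Marcus} carried such equivalences down to the alternating groups; see also \cite{Huang}. Brunat and Gramain \cite{BG} constructed perfect isometries between blocks of alternating groups of equal weight, including for the prime $2$. We obtain the corresponding equivalences of categories.

\begin{Theorem}\label{T:derived}
Any two blocks of $\OO\Al_n$ and $\OO\Al_{n'}$ of the same positive weight are Rickard equivalent, by a complex of $2$-permutation bimodules. In particular they are derived equivalent.
\end{Theorem}

The idea behind Theorem~\ref{T:main} is as follows. The sign automorphism of $k\Sy_n$ is trivial, but $k\Al_n$ is still the kernel of a derivation, which kills the even permutations and fixes the odd ones. We show that, up to inner derivations, this is the derivation `half the degree' plus a derivation of degree $-2$. (Derivations of degree $-2$ of quiver Hecke algebras occur, for other purposes, in work of Elias and Qi \cite{EQ}.) The next lemma lets us discard the second summand when we count eigenvalues.

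\begin{Lemma}\label{L:Schur}
Let $D$ be a finite-dimensional graded irreducible module for a graded $k$-algebra, and let $N\in\End_k(D)$. Suppose that $[N,x]$ is homogeneous of degree $\deg x-2$, for all $x$ in a set of homogeneous generators. Then $N$ is the sum of a scalar and an operator of degree $-2$.
\end{Lemma}

\begin{proof}
The homogeneous components of $N$ of degree other than $-2$ commute with the generators. They are scalars by Schur's lemma.
\end{proof}

\section{Known results on the symmetric groups}

\subsection{Jucys--Murphy elements}\label{SS:JM}

Permutations are composed from right to left. Put $s_p:=(p,p+1)$ and $L_p:=\sum_{q<p}(q,p)$. The $L_p$ commute with each other, $s_p$ commutes with $L_q$ for $q\neq p,p+1$, and
\begin{equation}\label{E:daha}
s_pL_{p+1}=L_ps_p+1,\qquad L_{p+1}s_p=s_pL_p+1 .
\end{equation}
So $s_p$ commutes with $L_p+L_{p+1}$ and $L_pL_{p+1}$.

The irreducible $K\Sy_n$-module $V^\lambda$ has Young's seminormal basis $\{v_T\}$, indexed by the standard $\lambda$-tableaux. Here $L_p$ multiplies $v_T$ by the content of the node containing $p$, and $s_pv_T$ lies in the span of $v_T$ and $v_{s_pT}$. Hence an element which multiplies each $v_T$ by a function of its contents commutes with $s_p$, provided that the function is symmetric in the $p$-th and $(p+1)$-st contents.

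For $\bj\in\{0,1\}^n$, the $\OO$-algebra generated by $L_1,\dots,L_n$ contains an idempotent $e(\bj)$ which selects the eigenvalues of each $L_p$ that are congruent to $j_p$ modulo $2$. The block idempotents of $\OO\Sy_n$ are sums of these. Let $\sigma$ be the automorphism $g\mapsto\sgn(g)g$ of $\OO\Sy_n$. As $\sigma(L_p)=-L_p$, each $e(\bj)$ is fixed by $\sigma$. So $e(\bj)\in\OO\Al_n$.

\subsection{The grading}

In $k\Sy_n$ set $y_p:=\sum_\bj(L_p+j_p)e(\bj)$ and $z_p:=y_p+y_{p+1}$. These elements are nilpotent. Define $\psi_p$ by
\begin{equation}\label{E:psi}
\psi_pe(\bj):=\begin{cases}(s_p+1)(1+z_p)^{-1}e(\bj),&\text{if }j_p=j_{p+1},\\
\bigl(s_p(L_p+L_{p+1})+1\bigr)e(\bj),&\text{if }j_p\neq j_{p+1}.\end{cases}
\end{equation}
These are the generators of \cite[Section~3.3]{BK1}, for the explicit choice of power series suggested there, written in characteristic $2$. By the main theorem of that paper, $k\Sy_n$ is generated by the $e(\bj)$, $y_p$ and $\psi_p$. It has a grading in which $e(\bj)$ has degree $0$, $y_p$ has degree $2$, and $\psi_pe(\bj)$ has degree $-2$ if $j_p=j_{p+1}$ and degree $2$ otherwise.

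We need the following relations. We have $\psi_pe(\bj)=e(s_p\bj)\psi_p$, the elements $\psi_p$ and $\psi_q$ commute if $|p-q|>1$, and $\psi_p^2e(\bj)=0$ if $j_p=j_{p+1}$. If $P$ is a power series in $y_1,\dots,y_n$, and $P^{s_p}$ is obtained from it by exchanging $y_p$ and $y_{p+1}$, then
\begin{equation}\label{E:dd}
\psi_pP\,e(\bj)=\Bigl(P^{s_p}\psi_p+\delta_{j_p,j_{p+1}}\frac{P+P^{s_p}}{z_p}\Bigr)e(\bj).
\end{equation}

Each $D^\mu$ can be graded so that all $\dim_ve(\bj)D^\mu$ are invariant under $v\mapsto v^{-1}$ \cite{BK2}. We always use such a grading.

\subsection{Graded decomposition numbers}\label{SS:Fock}

Let $f_0,f_1$ be the operators of \cite{LLT} on the Fock space, which is the free ${\mathbb Z}[v^{\pm1}]$-module on the set of partitions. Write $[m]=(v^m-v^{-m})/(v-v^{-1})$ and $f_j^{(m)}=f_j^m/[m]!$. The graded decomposition numbers $d_{\lambda\mu}(v)\in{\mathbb N}[v^{\pm1}]$ of $k\Sy_n$ satisfy $d_{\lambda\mu}(1)=d_{\lambda\mu}$ and $d_{\mu\mu}(v)=1$, and they vanish unless $\mu$ dominates $\lambda$. Put $G(\mu):=\sum_\lambda d_{\lambda\mu}(v)\lambda$. The formula for the graded characters of Specht modules \cite{BKW,BK2} says that
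\begin{equation}\label{E:Fock}
f_{j_n}\cdots f_{j_1}\varnothing=\sum_\mu\bigl(\dim_ve(\bj)D^\mu\bigr)\,G(\mu).
\end{equation}
(Our partitions are the conjugates of those in \cite{BKW,BK2}.) Thus the graded decomposition numbers and the graded characters of the $D^\mu$ determine each other.

Let $m_l$ be the number of nodes $(p,q)$ of a strict partition $\mu$ with $p+q=l+1$. By \cite[Section~6]{LLT}, the vector $\cdots f_0^{(m_3)}f_1^{(m_2)}f_0^{(m_1)}\varnothing$ equals $\mu$ plus a combination of less dominant partitions. So $G(\mu)$ occurs in it with coefficient $1$. By \eqref{E:Fock}, $D^\mu$ has a weight space of graded dimension $\prod_l[m_l]!$.

\begin{Lemma}\label{L:parity}
All degrees occurring in $D^\mu$ are congruent to $m(\mu)$ modulo $2$.
\end{Lemma}

\begin{proof}
The generators have even degree and $D^\mu$ is irreducible. So all degrees have the parity of $\sum_l\binom{m_l}2$, which is the parity of $\sum_l\lfloor m_l/2\rfloor$. Row $p$ contributes to $m_l$ for $p\leq l<p+\mu_p$. These intervals are nested, as $\mu$ is strict. So exactly $\mu_p$ of the $m_l$ are at least $p$, and $\sum_l\lfloor m_l/2\rfloor=m(\mu)$.
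\end{proof}

\section{Difference characters and an exterior algebra}

A \emph{supermodule} for $\Sy_n$, over $K$ or $k$, is a finite-dimensional module $M=M_0\oplus M_1$ in which even permutations preserve the two summands and odd permutations exchange them. In this context `even' and `odd' always refer to the sign of permutations, and not to the grading of Section~2. We write $\sdim M:=\dim M_0-\dim M_1$, and $\delta_M$ for the (Brauer) character of $M_0$ minus that of $M_1$, as a function on $\Al_n$. If $n\geq2$, the supermodules are the modules induced from $\Al_n$. In particular $V^\lambda$ is a supermodule for self-conjugate $\lambda$, and so is $D^\mu$ for splitting $\mu$.

Let $\Lambda$ be the exterior algebra over ${\mathbb Z}$ on generators $x_1,x_3,x_5,\dots$. It has a basis consisting of the $x_\lambda:=x_{h_1}\wedge\dots\wedge x_{h_r}$, where $\lambda$ is self-conjugate with diagonal hook lengths $h_1>\dots>h_r$. Words act on $\Lambda$ on the right, as follows. We put $\xi\cdot\la_0:=\xi\wedge x_1$ and $\xi\cdot\la_1:=0$. The letter $\lb_j$ acts as the derivation (without signs) which sends $x_h$ to $x_{h+2}$ if $\frac{h+1}2\equiv j\pmod2$, and to $0$ otherwise. So $\la_0$ adds a diagonal node to $\lambda$, and $\lb_j$ adds a symmetric pair of nodes of residue $j$ in all possible ways. Induction on $h$ gives
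\begin{equation}\label{E:Psi}
\xi\cdot\Psi_h=\xi\wedge x_h .
\end{equation}

A supermodule $M$ for $\Sy_n$ defines a linear form $\beta_M$ on the span of the $x_\lambda$ with $|\lambda|=n$, by
\[
\beta_M(x_{h_1}\wedge\dots\wedge x_{h_r}):=\frac{\delta_M(g(h_1,\dots,h_r))}{\rho_{h_1}\cdots\rho_{h_r}} .
\]
The distinct odd numbers $h_1,\dots,h_r$ may be taken in any order here, because two adjacent cycles of odd length are exchanged by an odd permutation.

Next we attach an idempotent of $\OO\Al_n$ to each word $w$ of size $n$. Let $\bj=\bj(w)$, and let $R(w)$ be the set of those $p$ for which the entries $j_p,j_{p+1}$ come from a single letter $\lb_0$ or $\lb_1$. The elements
\[
u_p:=s_pL_p,\qquad p\in R(w),
\]
are even, and they commute with each other and with $e(\bj)$. By \eqref{E:daha},
\begin{equation}\label{E:u}
u_p^2+u_p=L_pL_{p+1}.
\end{equation}
Put $\omega_0:=0$ and $\omega_1:=\omega^2$. Modulo $2$, the eigenvalues of $u_p$ on the image of $e(\bj)$ are roots of $X^2+X+j_p$. So they lie in $\{\omega_{j_p},\omega_{j_p}+1\}$. Let $\varepsilon_w\in\OO\Al_n$ be the summand of $e(\bj)$ which selects, for every $p\in R(w)$, the eigenvalues of $u_p$ congruent to $\omega_{j_p}$.

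For $c\geq1$, let $j\in\{0,1\}$ be its residue and let $u(c)\in\OO$ be the root of $X^2+X+c^2$ which is congruent to $\omega_j$. Then
\begin{equation}\label{E:rho}
-h\,\rho_{h+2}=(2u(c)+1)\,\rho_h,\qquad\text{where }h=2c-1 .
\end{equation}
Indeed, the two sides are units with the same square, since $(2u(c)+1)^2=-h(h+2)$. They agree modulo $4$, since $-(2u(c)+1)/h$ is congruent to $1$ for even $c$ and to $1+2\omega$ for odd $c$.

\begin{Proposition}\label{P:ordinary}
We have $\sdim\varepsilon_wM=\beta_M(1\cdot w)$, for every word $w$ of size $n$ and every supermodule $M$ for $\Sy_n$ over $K$ or $k$.
\end{Proposition}

\begin{proof}
The cases $n\leq1$ are clear. Both sides are additive in the $\Al_n$-module $M_0$ and are compatible with reduction modulo $2$. As the decomposition map of $\Al_n$ is surjective, we may work over $K$.

Let $M[\la_j]$ be the sum of the eigenspaces of $L_n$ for eigenvalues congruent to $j$. Let $M[\lb_j]$ be the part of $M$ where $L_{n-1}$ and $L_n$ have eigenvalues congruent to $j$, and $u_{n-1}$ has eigenvalues congruent to $\omega_j$. These are supermodules for $\Sy_{n-1}$ and $\Sy_{n-2}$, respectively. If $w=w'{\mathsf x}$ for a letter ${\mathsf x}$, then $\varepsilon_wM=\varepsilon_{w'}M[{\mathsf x}]$. So by induction it is enough to prove that
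\begin{equation}\label{E:step}
\beta_{M[{\mathsf x}]}(x_\nu)=\beta_M(x_\nu\cdot{\mathsf x})
\end{equation}
for all self-conjugate $\nu$ of the appropriate size.

The element $L_n$ is an odd automorphism of $M[\la_1]$ which commutes with $\Sy_{n-1}$. So $\delta_{M[\la_1]}=0$, and therefore $\delta_{M[\la_0]}$ is the restriction of $\delta_M$. This proves \eqref{E:step} for $\la_1$ and $\la_0$.

Now let ${\mathsf x}=\lb_j$. We may assume that $M_0$ is irreducible. If $M_0\cong M_1$, then $M$ has an odd automorphism and both sides of \eqref{E:step} vanish. Otherwise $M=V^\lambda$ with $\lambda$ self-conjugate. Let $J$ act as $1$ on $M_0$ and as $-1$ on $M_1$. Write $M=\bigoplus_\tau V^\tau\otimes W_\tau$ over $\Sy_{n-2}$, so that $L_{n-1}$, $L_n$ and $s_{n-1}$ act on the spaces $W_\tau$. Then $J$ exchanges the summands for $\tau$ and $\tau'$. If $\tau=\tau'$, Schur's lemma shows that $J$ acts as a tensor product $J_\tau\otimes J'_\tau$ of involutions, where $J_\tau$ makes $V^\tau$ a supermodule. Suppose that $g\in\Al_{n-2}$ has the cycle type of $g_\nu$, and that $z$ is a polynomial in $L_{n-1},L_n,s_{n-1}$. By \eqref{E:Frob},
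\begin{equation}\label{E:trace}
\tr(Jgz,M)=\tr(J_\nu g,V^\nu)\,\tr(J'_\nu z,W_\nu).
\end{equation}

If $\nu\not\subset\lambda$, it follows that both sides of \eqref{E:step} vanish. If $\nu\subset\lambda$, then $\lambda\setminus\nu$ consists of two nodes with contents $\pm c$, where $c\geq1$. The diagonal hook lengths of $\lambda$ are obtained from those of $\nu$ by changing $h:=2c-1$ to $h+2$. Both sides vanish again unless $c\equiv j\pmod2$, which we now assume. List the diagonal hook lengths of $\nu$ as $h_1,\dots,h_{r-1},h$, and take $g:=g(h_1,\dots,h_{r-1},h)$.

The space $W_\nu$ has dimension $2$, and on it $L_n=-L_{n-1}$ and $L_{n-1}^2=c^2$. So $u:=u_{n-1}$ satisfies $u^2+u+c^2=0$ there, and $L_{n-1}uL_{n-1}^{-1}=-1-u$. As $L_{n-1}$ is odd, the eigenspaces of $u$ are two lines of opposite parity. Choose the signs of $J_\nu$ and $J'_\nu$ so that the line for $u(c)$ is even. Then \eqref{E:trace} gives
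\[
\tr(Jgu,M)=(2u(c)+1)\tr(J_\nu g,V^\nu)=(2u(c)+1)\,\delta_{M[\lb_j]}(g).
\]

On the other hand, $gu=\sum_{q\leq n-2}g\,(n-1,n)(q,n-1)$. The $q$-th term arises from $g$ by inserting $n,n-1$ after $q$ in its cycle. It has the cycle type of $g_\lambda$ only if $q$ lies in the last cycle of $g$. These $h$ terms are conjugate under powers of that cycle, and so are conjugate in $\Al_n$. The term with $q=n-2$ is the conjugate of $g(h_1,\dots,h_{r-1},h+2)$ by $s_{n-1}$. Hence
\[
\tr(Jgu,M)=-h\,\delta_M(g(h_1,\dots,h_{r-1},h+2)).
\]
Comparing the two expressions and using \eqref{E:rho}, we get \eqref{E:step}.
\end{proof}

\section{The sign derivation}

Let $\partial$ be the linear map on $k\Sy_n$ which kills even permutations and fixes odd permutations. It is a derivation, because $k$ has characteristic $2$. We correct it by the element
\[
F:=\sum_\bj F_\bj\,e(\bj),\qquad\text{where}\quad F_\bj:=\sum_{p<q,\ j_p=j_q}\frac{y_p}{1+y_p+y_q}.
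\]

\begin{Lemma}\label{L:derivation}
The derivation $\partial':=\partial+[F,\,\cdot\,]$ satisfies
\[
\partial'e(\bj)=0,\qquad \partial'\bigl(y_pe(\bj)\bigr)=(y_p+j_p)e(\bj),\qquad
\partial'\bigl(\psi_pe(\bj)\bigr)=\delta_{j_p,j_{p+1}}\,\psi_pe(\bj).
\]
\end{Lemma}

\begin{proof}
The first two formulas hold because $e(\bj)$ is even, $L_p$ is odd, and both commute with $F$.

Suppose that $j_p\neq j_{p+1}$. Then $\psi_pe(\bj)$ is even, by \eqref{E:psi}. It commutes with $F$ by \eqref{E:dd}, as $F_\bj^{s_p}=F_{s_p\bj}$.

Suppose that $j_p=j_{p+1}$, and omit the subscript $p$ and the factor $e(\bj)$. Then $z$ is odd and commutes with $s$, and $s=\psi(1+z)+1$. So
\[
\partial\psi=\frac{s}{1+z}+\frac{(s+1)z}{(1+z)^2}=\frac{s+z}{(1+z)^2}=\frac{\psi+1}{1+z}.
\]
Only the pair $(p,p+1)$ contributes to $F_\bj+F_\bj^{s}$, which therefore equals $z/(1+z)$. Then \eqref{E:dd} gives $[F,\psi]=(z\psi+1)/(1+z)$. The sum of these two expressions is $\psi$.
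\end{proof}

\begin{Proposition}\label{P:modular}
Let $\mu$ be a splitting partition of $n$. For one of the two supermodule structures on $D=D^\mu$ we have
\[
\sdim\varepsilon_wD=\ii^{\,t(w)-m(\mu)}\ch(w,\mu)\big|_{v=\ii},\qquad\text{for all words $w$ of size $n$}.
\]
\end{Proposition}

\begin{proof}
Choose either structure, let $\theta$ be the projection onto $D_1$ along $D_0$, and put $\theta':=\theta+F$. For $x\in k\Sy_n$ we have $[\theta,x]=\partial x$ and $[\theta',x]=\partial'x$, as operators on $D$. We count the eigenvalues of $\theta'$ on a certain subspace in two ways.

\smallskip\noindent\emph{Step 1: counting by degree.}
Let $\inv(\bj)$ be the number of pairs $p<q$ with $j_p=1$ and $j_q=0$. By Lemma~\ref{L:parity}, we can define an operator $E$ which acts on the degree $a$ component of $e(\bj)D$ as the integer $\frac12(a-m(\mu))+\inv(\bj)$, read in $k$. Then
\[
[E,e(\bj)]=0,\qquad[E,y_p]=y_p,\qquad[E,\psi_pe(\bj)]=\delta_{j_p,j_{p+1}}\psi_pe(\bj).
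\]
By Lemma~\ref{L:derivation}, $\theta'+E$ commutes with $e(\bj)$ and $\psi_p$, and its commutator with $y_pe(\bj)$ is $j_pe(\bj)$. So Lemma~\ref{L:Schur} gives
\begin{equation}\label{E:theta}
\theta'=E+c+N,\qquad\text{with $c\in k$ and $N$ of degree $-2$}.
\end{equation}

Fix $w$, and write $\bj=\bj(w)$, $t=t(w)$, $R=R(w)$ and $\psi_w:=e(\bj)\prod_{p\in R}\psi_p$. For $p\in R$, we have $\psi_p^2=0$, $\psi_py_{p+1}\psi_p=\psi_p$ and $\psi_py_p+y_{p+1}\psi_p=1$ on $e(\bj)D$. So any module $M$ for these operators satisfies $M=\psi_pM\oplus y_{p+1}\psi_pM$, with $y_{p+1}$ injective on $\psi_pM$. Moreover $\psi_pM$ is the image of the idempotent $\psi_py_{p+1}$. It follows that
\[
\dim_v\psi_wD=\frac{\dim_ve(\bj)D}{(1+v^2)^t}=v^{-t}\ch(w,\mu).
\]
As $[\theta',\psi_w]=t\psi_w$, the graded subspace $\psi_wD$ is stable under $\theta'$. By \eqref{E:theta}, $\theta'$ is triangular on it, with eigenvalues $c$ and $c+1$. Let $n_w$ be the multiplicity of $c$ minus the multiplicity of $c+1$. Then
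\begin{equation}\label{E:nw}
n_w=(-1)^{\inv(\bj)}\,\ii^{-t-m(\mu)}\ch(w,\mu)\big|_{v=\ii}.
\end{equation}

\smallskip\noindent\emph{Step 2: words containing $\la_1$.}
Suppose that the entry $j_q$ comes from a letter $\la_1$. Then $L_q$ is odd and invertible on $e(\bj)D$, commutes with $\varepsilon_w$ and $\psi_w$, and satisfies $\theta'L_q=L_q(\theta'+1)$. So $\sdim\varepsilon_wD=0$ and $n_w=0$. By \eqref{E:nw}, the proposition holds for $w$.

\smallskip\noindent\emph{Step 3: counting by sign.}
Suppose that $w$ does not contain $\la_1$ and that $e(\bj)D\neq0$. Then $\inv(\bj)$ is even. Let $t_j$ be the number of letters $\lb_j$ in $w$. Note that $2t_1$ is the number of nodes of residue $1$ in $\mu$, so $t_1$ does not depend on $w$.

Let $H$ be the algebra of operators on $e(\bj)D$ generated by $L_1,\dots,L_n$ and the $s_p$ with $p\in R$. It contains $F$, $\varepsilon_w$ and $\psi_w$. Take a maximal chain of subspaces of $e(\bj)D$ which are stable under $H$ and $\theta$. The images of $\varepsilon_w$ and $\psi_w$ are images of idempotents of $H$. So $\sdim\varepsilon_wD$ and $n_w$ can be computed one factor at a time.

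Let $M$ be a factor. Consider the elements $L_q$, where $j_q$ comes from a letter $\la_0$, and the elements $L_p+L_{p+1}$ and $L_pL_{p+1}+j_p$, where $p\in R$. Each is nilpotent, central in $H$, and either even or odd. So its image is a proper subspace of $M$ stable under $H$ and $\theta$, and hence is zero. Thus on $M$ we have $y_q=0$ and
\[
y_p=y_{p+1},\qquad y_p^2=\psi_p^2=0,\qquad\psi_py_p+y_p\psi_p=1,\qquad s_p=\psi_p+1\qquad(p\in R).
\]
So $H$ acts through a tensor product of $t$ algebras of $2\times2$ matrices. From these relations we get $[u_p,s_p]=s_p$ and $[u_p,L_p]=L_p$. The first of these shows that $u_p$ has both of its possible eigenvalues. Hence $\varepsilon_w$ is an even idempotent of rank one in this matrix algebra. Any even or odd vector of $\varepsilon_wM$ generates an irreducible $H$-submodule which is stable under $\theta$. It follows that $M$ is irreducible over $H$, and that $\varepsilon_wM$ and $\psi_wM$ are lines. Let $\epsilon\in\{0,1\}$ be the parity of the line $\varepsilon_wM$.

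The operator $\theta+\sum_{p\in R}u_p$ commutes with $H$ on $M$. So it is a scalar, and evaluating it on $\varepsilon_wM$ gives
\[
\theta=\epsilon+\sum_{p\in R}(u_p+\omega_{j_p}).
\]
In $F_\bj$, the terms for the pairs $(p,q)$ and $(p+1,q)$ cancel on $M$ whenever $p\in R$ and $q>p+1$. The terms whose first index comes from $\la_0$ vanish. So $F=\sum_{p\in R}y_p$ on $M$. Now $u_p+y_p=\psi_pL_p+j_p$, and this acts on $\psi_pM$ as $1+j_p$. Therefore $\theta'$ acts on the line $\psi_wM$ as
\[
\epsilon+\sum_{p\in R}(1+j_p+\omega_{j_p})=\epsilon+t_0+t_1\omega_1=\epsilon+t+t_1(1+\omega_1).
\]
This is $c$ or $c+1$. So $c_0:=c+t_1(1+\omega_1)$ lies in ${\mathbb F}_2$, and it is independent of $w$ and $M$. Summing over the factors $M$, we find that $\sdim\varepsilon_wD=(-1)^{c_0+t}n_w$. Together with \eqref{E:nw}, this is the required formula up to the sign $(-1)^{c_0}$. If that sign is $-1$, we exchange $D_0$ and $D_1$.
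\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

Give $D=D^\mu$ the supermodule structure of Proposition~\ref{P:modular}, and let $\varphi^\mu_+$ be the Brauer character of $D_0$. Propositions~\ref{P:ordinary} and~\ref{P:modular} give
\begin{equation}\label{E:key}
\beta_{D^\mu}(1\cdot w)=\ii^{\,t(w)-m(\mu)}\ch(w,\mu)\big|_{v=\ii}\ \in{\mathbb Z}
\end{equation}
for all words $w$ of size $n$. By \eqref{E:Psi} we have $1\cdot\Psi_{h_1}\cdots\Psi_{h_r}=x_\lambda$. Every word in $\Psi_{h_1}\cdots\Psi_{h_r}$ has $t(w)=\frac{n-r}2$. So $C_{\mu\lambda}=\beta_{D^\mu}(x_\lambda)$ is an integer, and this is the stated formula for $(\varphi^\mu_+-\varphi^\mu_-)(g_\lambda)$.

On elements of odd order, $\chi^\lambda_+-\chi^\lambda_-=\sum_\mu d^-_{\lambda\mu}(\varphi^\mu_+-\varphi^\mu_-)$. Evaluating at $g_\nu$ and using \eqref{E:Frob}, we get $\sum_\mu d^-_{\lambda\mu}C_{\mu\nu}=\delta_{\lambda\nu}$. The matrices are square, by Brauer's permutation lemma for the action of $\Sy_n/\Al_n$. This completes the proof. \qed

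\medskip
Let us see how Murray's theorem follows. By Lemma~\ref{L:parity}, all exponents of $v$ in $\ch(w,\mu)$ have the parity of $t(w)+m(\mu)$. A Laurent polynomial with odd exponents which is invariant under $v\mapsto v^{-1}$ vanishes at $\ii$. So $C_{\mu\lambda}=0$ unless $\frac{n-r}2\equiv m(\mu)\pmod2$. As $g_\lambda$ is inverted by a product of $\frac{n-r}2$ transpositions, inversion multiplies $\varphi^\mu_+-\varphi^\mu_-$ by $(-1)^{m(\mu)}$.

It is also useful to have \eqref{E:key} in a form which gives the columns of $(d^-_{\lambda\mu})$ directly. For splitting $\mu$ put $\pi_\mu:=\ii^{-m(\mu)}\sum_\lambda d^-_{\lambda\mu}x_\lambda$. The forms $\sum_\mu d^-_{\lambda\mu}\beta_{D^\mu}$ are dual to the $x_\lambda$. So
\begin{equation}\label{E:columns}
\sum_{\mu\ \text{splitting}}\ch(w,\mu)\big|_{v=\ii}\;\pi_\mu=\ii^{-t(w)}\,(1\cdot w).
\end{equation}

\section{Proof of Theorem \ref{T:rock}}

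The strict partitions with core $\kappa$ and weight $2d$ are the $\kappa+2\nu$, where $\nu$ is a partition of $2d$. By Proposition~\ref{P:Benson}, the splitting ones are the $\mu(\beta)$, for which $\nu'=2\beta'$. A self-conjugate partition has a $2$-quotient of the form $(\alpha,\alpha')$. So, by counting, the $\lambda(\alpha)$ are all the self-conjugate partitions in the block. We use the result of James--Mathas \cite{JM} and Turner \cite[Theorem~132]{Turner} (see also \cite{Fayers}) that
\begin{equation}\label{E:Turner}
d_{\kappa+2\tau,\,\kappa+2\nu}=[\Delta(\tau'):L(\nu')].
\end{equation}

Let $j$ be the residue of $\ell$, and read subscripts modulo $2$. For a partition $\gamma$ of $d$ put
\[
Y_\gamma:=\cdots f_{j+1}^{(2\gamma_2)}f_j^{(2\gamma_2)}\,f_{j+1}^{(2\gamma_1)}f_j^{(2\gamma_1)}\,\kappa .
\]
In a partition $\kappa+2\tau$ of weight at most $\ell+1$, every row ends in a node of residue $j+1$. So an operator $f_{j+1}^{(m)}f_j^{(m)}$ can reach it only from a partition of the same form, by adding two nodes to each of $m$ rows. The powers of $v$ from the two steps cancel. By Pieri's rule, the coefficient of $\kappa+2\tau$ in $Y_\gamma$ is the dimension of the weight space $\Delta(\tau')_{2\gamma}$; compare \cite{LM}.

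As $\kappa$ is alone in its block, it equals the monomial in divided powers attached to it in Section~\ref{SS:Fock}. So by \eqref{E:Fock}, $Y_\gamma=\sum_\nu a_\nu(v)G(\kappa+2\nu)$, where $a_\nu(v)$ is the graded dimension of a weight space of $D^{\kappa+2\nu}$, divided by the corresponding product of quantum factorials. This is the graded dimension of a divided power weight space, so it lies in ${\mathbb N}[v^{\pm1}]$ \cite{BK2}. The coefficient of $\kappa+2\nu$ in $Y_\gamma$ is constant, and it equals $a_\nu(v)$ plus an element of ${\mathbb N}[v^{\pm1}]$. So $a_\nu$ is constant. Then \eqref{E:Turner} and unitriangularity give $a_\nu=\dim L(\nu')_{2\gamma}$. If $\nu'=2\beta'$ this is $\dim L(\beta')_\gamma$, as $L(2\beta')$ is the Frobenius twist of $L(\beta')$.

At $v=\ii$ we have $[2m]!/[2]^m=m!$ and $[2m+1]=(-1)^m$. So, for the purpose of evaluating at $\ii$, we may replace $f_j^{(2m)}$ by $\lb_j^m/m!$ and $f_j^{(2m+1)}$ by $(-1)^m\la_j\lb_j^m/m!$. The multiple of a word obtained in this way from $\kappa$ sends $1\in\Lambda$ to a multiple of $x_\kappa$, since $\kappa$ is the only partition with its residues. Thus \eqref{E:columns} gives
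\[
\sum_\beta\dim L(\beta')_\gamma\;\pi_{\mu(\beta)}=z\;x_\kappa\cdot\prod_{p}\frac{\lb_j^{\gamma_p}}{\gamma_p!}\frac{\lb_{j+1}^{\gamma_p}}{\gamma_p!},
\]
for a scalar $z$ which is independent of $\gamma$.

Every diagonal hook length $h$ of $\kappa$ satisfies $\frac{h+1}2\equiv j\pmod 2$. So the $p$-th factor on the right adds $4$ to $\gamma_p$ of the indices in a wedge product, in all possible ways. By Pieri's rule again, the right-hand side is
\[
z\sum_\alpha\dim\Delta(\alpha')_\gamma\,x_{\lambda(\alpha)}=z\sum_{\alpha,\beta}[\Delta(\alpha'):L(\beta')]\dim L(\beta')_\gamma\;x_{\lambda(\alpha)}.
\]
The matrix $(\dim L(\beta')_\gamma)$ is invertible. Hence $\pi_{\mu(\beta)}=z\sum_\alpha[\Delta(\alpha'):L(\beta')]\,x_{\lambda(\alpha)}$. So the column of $(d^-_{\lambda\mu})$ indexed by $\mu(\beta)$ is a scalar multiple of the asserted one. The latter has an entry $1$, and $(d^-_{\lambda\mu})$ is invertible over ${\mathbb Z}$. So the scalar is $\pm1$. \qed

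\section{Proof of Theorem \ref{T:derived}}

Let $B=\OO\Sy_nb$ and $B'=\OO\Sy_{n'}b'$ be blocks of the same positive weight. They cover the blocks $B_0=\OO\Al_nb$ and $B'_0=\OO\Al_{n'}b'$. It is enough to treat the case where the cores are $(\ell,\dots,1)$ and $(\ell+1,\dots,1)$, with $\ell\geq0$. Then the two blocks are related by the simple reflection for the residue $j$ of $\ell$.

We recall the complex of Chuang and Rouquier. For $0\leq m\leq n$, let $e_m\in\OO\Sy_n$ and $e'_m\in\OO\Sy_{n'}$ be the sums of those $e(\bj)$ with $j_p=j$ for all $p>m$. Put
\begin{align*}
P_m&:=\{x\in\OO\Sy_{n'}e'_m\mid xs_p=-x\text{ for }m<p<n'\},\\
Q_m&:=\{y\in e_mB\mid s_py=y\text{ for }m<p<n\}.
\end{align*}
Then $P_m\subseteq P_{m+1}$ and $Q_m\subseteq Q_{m+1}$. Let $X$ be the complex of $(B',B)$-bimodules
\[
\cdots\longrightarrow P_m\otimes_{\OO\Sy_m}Q_m\longrightarrow P_{m+1}\otimes_{\OO\Sy_{m+1}}Q_{m+1}\longrightarrow\cdots\longrightarrow P_n\otimes_{\OO\Sy_n}Q_n\longrightarrow0,
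\]
with differential $x\otimes y\mapsto x\otimes y$. By \cite[Theorem~6.4 and the proof of Theorem~7.2]{CR}, $X$ is a Rickard complex of $2$-permutation bimodules. Thus its terms are projective on each side, and the natural maps from $B$ to $\End^\bullet_{B'}(X)$ and from $B'$ to $\End^\bullet_{B}(X)$ are homotopy equivalences of complexes of bimodules.

We will split $X$ into an even and an odd part. There are two obstacles: $\sigma$ does not preserve $P_m$ and $Q_m$, and $2$ is not invertible. We deal with them by correcting $\sigma$, much as we corrected $\partial$ in Lemma~\ref{L:derivation}. Define a unit of $\OO\Sy_n$ by
\[
U_n:=\sum_\bj e(\bj)\prod_{p<q,\ j_p=j_q}\frac{1+L_p-L_q}{1+L_p+L_q},
\]
and an automorphism by $\tau(x):=U_n^{-1}\sigma(x)U_n$. Note that $U_n\equiv1\pmod2$. So $\tau$ is the identity modulo $2$.

\begin{Lemma}\label{L:tau}
The automorphisms $\tau$ are compatible with the inclusions $\OO\Sy_m\subseteq\OO\Sy_n\subseteq\OO\Sy_{n'}$. They preserve $P_m$ and $Q_m$.
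\end{Lemma}

\begin{proof}
The element $U_nU_m^{-1}$ acts on seminormal bases by a function which is symmetric in the first $m$ contents. So it commutes with $\Sy_m$, by Section~\ref{SS:JM}. This gives the first claim.

Let $m<p<n'$, and write $s=s_p$ and $z=L_{p+1}-L_p$. For the same reason $U_{n'}e'_m=(1-z)Z$, where $Z$ commutes with $s$ and $z$. By \eqref{E:daha} we have $sz+zs=2$, and hence
\[
(1-z)(1+s)=-(1-s)(1+z),\qquad(1+s)(1-z)=-(1+z)(1-s).
\]
If $x\in P_m$ then $\sigma(x)(1-s)=0$. So the first identity gives
\[
\tau(x)(1+s)=U_{n'}^{-1}\sigma(x)(1-z)(1+s)Z=0.
\]
Likewise, let $m<p<n$ and write $U_ne_m=(1-z)Z$. If $y\in Q_m$ then $(1+s)\sigma(y)=0$. The elements $1\pm z$ and $Z$ are invertible on the image of $e_m$, and the second identity gives
\[
(1-s)\tau(y)=-Z^{-1}(1+z)^{-1}(1+s)\sigma(y)U_n=0.
\]
As $\tau$ fixes every $e(\bj)$, the lemma follows.
\end{proof}

By the lemma, we can define a chain map $J$ of $X$ by
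\[
J(x\otimes y):=U_{n'}\tau(x)\otimes\tau(y)U_n^{-1}.
\]
It satisfies $J(a'\xi a)=\sigma(a')J(\xi)\sigma(a)$, for $a'\in B'$ and $a\in B$. The lattices $P_m$ and $Q_m$ are pure in the group rings, so $\tau$ is the identity modulo $2$ on each of them. Hence $J=1-2N$, for an $\OO$-linear chain map $N$. Then $J^2=1+4\Gamma$, where $\Gamma:=N^2-N$. As $J^2$ is a map of bimodules and $X$ is torsion-free, $\Gamma$ is a map of bimodules.

The ring $\OO[\Gamma]$ is a product of complete local rings with residue field $k$. By Hensel's lemma, it contains an element $T$ with $T^2-T=\Gamma$. Then $(1-2T)^2=J^2$, and $T$ commutes with $J$. So $\tilde J:=J(1-2T)^{-1}$ is an involution. It is again a $\sigma$-semilinear chain map, and it is congruent to $1$ modulo $2$. Therefore the projections $\frac12(1\pm\tilde J)$ are defined over $\OO$. They split $X$ into two complexes $X_0$ and $X_1$ of $(B'_0,B_0)$-bimodules, which are exchanged by odd permutations on either side.

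As $n,n'\geq2$, it follows that $X\cong B'\otimes_{B'_0}X_0\cong X_0\otimes_{B_0}B$. So, as complexes of $B_0$-bimodules,
\[
\End^\bullet_{B'}(X)\cong\End^\bullet_{B'_0}(X_0)\oplus\Hom^\bullet_{B'_0}(X_0,X_1).
\]
The natural map from $B$ sends its even part to the first summand and its odd part to the second. A direct summand of a homotopy equivalence is a homotopy equivalence. So $B_0\to\End^\bullet_{B'_0}(X_0)$ is one, and by symmetry so is $B'_0\to\End^\bullet_{B_0}(X_0)$. The terms of $X_0$ are summands of restrictions of the terms of $X$. So they are $2$-permutation bimodules, projective on each side. Thus $X_0$ is the required Rickard complex. \qed

\section{Odd characteristic and ungraded data}

We end with two limits of the method. First, Theorem~\ref{T:main} is special to characteristic $2$. In odd characteristic the sign automorphism sends $e(\bj)$ to $e(-\bj)$, and it corresponds to a symmetry of the underlying quiver \cite{BM}. There is then no sign derivation, and our argument does not relate the splitting of a module to its grading.

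Second, Theorem~\ref{T:main} uses the degrees in $D^\mu$ only modulo $4$, and their parity is given by Lemma~\ref{L:parity}. In Rouquier blocks the grading disappears from the answer, by Theorem~\ref{T:rock}. We do not know whether, in every block, the numbers $d^-_{\lambda\mu}$ can be expressed through ungraded decomposition numbers of symmetric groups.

\end{document}
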